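\documentclass[12pt,twoside,a4paper]{article}

\usepackage{amsmath,amsthm,amssymb,hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\br}{\operatorname{br}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\gp}[1]{\langle#1\rangle}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\iso}{\cong}
\newcommand{\isoto}{\overset{\sim}{\to}}
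\newcommand{\pr}{\operatorname{pr}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\sEnd}{\underline{\End}}
\newcommand{\sHom}{\underline{\Hom}}
\newcommand{\tensor}{\otimes}
\newcommand{\tr}{\operatorname{tr}}

\title{On the central units of finite order in a block of a finite group algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the central units of finite order in a $p$-adic block of a finite group $G$ all come from the center of $G$, provided that the center of the fusion system of the block does. Together with the $Z_{p}^{\ast}$-theorem this answers a question going back to Robinson: the principal block of a group without nontrivial normal $p'$-subgroups has only trivial central units of finite order. It follows that every perfect isometry between two such blocks identifies the centers of the groups, as a $p$-permutation equivalence would. The main tool is a grading on a block of a centralizer, which we control by means of Hochschild cohomology.
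\end{abstract}

\section{Introduction}\label{sec:intro}

Blocks of finite group algebras can be compared at several levels. A splendid Rickard equivalence gives rise to a $p$-permutation equivalence, the latter gives rise to an isotypy \cite{BP}, and an isotypy is a compatible family of perfect isometries \cite{Broue}. One would like to know how far these steps can be reversed. McHugh \cite{McHugh1} determined the first obstruction, namely the cokernel of the map from the trivial source ring to the ring of $p$-rational virtual characters. Further obstructions, and examples, appear in \cite{McHugh2} and \cite{Huang}.

The widest gap is at the bottom of this hierarchy. A $p$-permutation equivalence identifies the defect groups and fusion systems of the two blocks. The definition of a perfect isometry does not mention a single $p$-subgroup, and what it provides is an isomorphism between the centers of the block algebras. Does this isomorphism at least carry central $p$-elements of one group to central $p$-elements of the other? To decide this one must be able to recognize group elements among the central units of a block, and that is the problem we solve here.

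Let $(\K,\OO,k)$ be a $p$-modular system with $k$ algebraically closed, let $G$ be a finite group, and let $b$ be a block idempotent of $\OO G$. Call a central unit of $\OO Gb$ \textit{trivial} if it has the form $\zeta gb$ with $\zeta\in\OO^{\times}$ and $g\in Z(G)$. By a classical theorem of Berman and Higman, the central units of finite order in $\Z G$ are the elements of $\pm Z(G)$. The proof estimates the absolute values of the coefficients, so it does not apply to $\OO Gb$. The $p$-adic problem goes back to Robinson \cite{Robinson}, who found a nontrivial central unit of order $p$ in the principal block of a suitable minimal counterexample to the $Z_{p}^{\ast}$-theorem. This left the question of whether a principal block, of a group with $O_{p'}(G)=1$, can ever have such a unit. The answer is negative for $p$-groups, by the work of Roggenkamp, Scott and Weiss (see \cite{Weiss}), and for $p$-constrained groups, by a theorem of Hertweck \cite{Hertweck}. To our knowledge the general case has remained open.

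It turns out that the answer, for an arbitrary block, is dictated by the center $Z(\FF)$ of its fusion system $\FF$ (see Theorem \ref{thm:trivial}):

\begin{theorem}\label{thm:introA}
If $Z(\FF)\leq Z(G)$ then every central unit of finite order in $\OO Gb$ is trivial.
\end{theorem}

\noindent The proof does not use the classification of finite simple groups. The $Z_{p}^{\ast}$-theorem, which for odd $p$ does use it, says that the hypothesis holds for the principal block whenever $O_{p'}(G)=1$. Thus Robinson's question is settled for all groups and all primes (see Corollary \ref{cor:principal}):

\begin{corollary}\label{cor:introB}
If $O_{p'}(G)=1$ then every central unit of finite order in the principal block of $\OO G$ is trivial.
\end{corollary}

In Corollary \ref{cor:isometry} we deduce that a perfect isometry between two such blocks induces an isomorphism between the centers of the groups, and that up to a linear character it satisfies the compatibility condition of an isotypy at every central $p$-element. Corollary \ref{cor:morita} shows that whether a Morita equivalence between such blocks is a $p$-permutation equivalence can be decided modulo the centers. In Theorem \ref{thm:converse} we prove the converse of Theorem \ref{thm:introA}, and we show that in \textit{every} block the central $p$-th roots of unity, taken modulo scalars, form a group isomorphic to $\Omega_{1}(Z(\FF))$. In particular the rank of $Z(\FF)$ is invariant under perfect isometries. These last results, and only these, depend on the recent proof of the blockwise Alperin weight conjecture \cite{OpenAI}. We do not determine the units of higher order when $Z(\FF)\not\leq Z(G)$, nor do we solve the lifting problem for perfect isometries beyond the center.

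The proof of Theorem \ref{thm:introA} goes as follows. Given a central unit $z$ of order $p$ that is not a scalar, character theory provides a Brauer element $(u,e)$ such that $uz^{-1}$ does not act freely on $ekGb$. In Section \ref{sec:central} we use the nilpotent operator $u-z$ to put a $\Z$-grading on the block $A=kC_{G}(u)e$, and we show that $HH^{2}(A)$ vanishes in negative degrees. Since $A$ lifts to an order in a semisimple algebra, this forces $Z(A)$ into degree $0$. It follows that the Brauer homomorphism maps $Z(kGb)$ onto $Z(A)$, and hence that $u\in Z(\FF)$. Sections \ref{sec:modules} and \ref{sec:hochschild} contain the preparations.

Several ingredients are adapted from elsewhere. Modules with an operator whose $p$-th power vanishes are the subject of the hopfological algebra of Khovanov and Qi \cite{Qi}. Lemma \ref{lem:morita} is a version, in that setting, of the Morita invariance of the Hochschild complex \cite{Keller}. The proof of Lemma \ref{lem:generates} follows a familiar indecomposability argument (compare \cite{Bridgeland}), and Lemma \ref{lem:grading} is an instance of the principle that rigid modules are gradable (compare \cite{KMV}). Blocks in which $u\in Z(\FF)$ is \textit{assumed} have been studied by K\"ulshammer, Okuyama and Watanabe \cite{KOW} and by Biland \cite{Biland}.

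\section{Modules with a Nilpotent Endomorphism}\label{sec:modules}

We first fix some notation. Set $R=k[t]/(t^{p})$. If $V$ and $V'$ are $R$-modules then $t$ acts on $V\tensor_{k}V'$ as $t\tensor 1+1\tensor t$, and on $\Hom_{k}(V,V')$ as the operator $\partial$ given by $\partial f=tf-ft$. Note that
\begin{equation}\label{eqn:norm}
\partial^{p-1}f=\sum_{i=0}^{p-1}t^{i}ft^{p-1-i}.
\end{equation}
If one of $V$, $V'$ is free then so are $V\tensor_{k}V'$ and $\Hom_{k}(V,V')$. Set
\begin{equation*}
\widehat{H}(V)=\ker(t)/\im(t^{p-1}).
\end{equation*}
Then $V$ is free if and only if $\widehat{H}(V)=0$, and in this case we also have $\ker(t^{p-1})=\im(t)$.

Let $B$ be a block algebra of $kG$. We write $\MM(B)$ for the category of finitely generated right $B\tensor_{k}R$-modules that are projective over $B$. An object is thus a pair $(N,y)$, where $N$ is a projective $B$-module and $y\in\End_{B}(N)$ satisfies $y^{p}=0$. A projective $B$-module $P$ is regarded as the object $(P,0)$. The objects of $\MM(B)$ form a thick subcategory of the stable category of the symmetric algebra $B\tensor_{k}R$, and by (\ref{eqn:norm}) and Higman's criterion the stable homomorphisms are given by
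\begin{equation*}
\sHom(N,N')=\widehat{H}(\Hom_{B}(N,N')).
\end{equation*}
We write $\gp{N}$ for the thick subcategory generated by $N$.

Say that $N$ and $N'$ are \textit{orthogonal} if $\Hom_{B}(N,N')$ is free over $R$, or equivalently if there are no nonzero stable homomorphisms from $N$ to any shift of $N'$. As $B$ is symmetric, $\Hom_{B}(N',N)$ is dual to $\Hom_{B}(N,N')$, so this relation is symmetric. An object is free over $R$ exactly when it is orthogonal to $B$, hence to all of $\gp{B}$.

\begin{lemma}\label{lem:splitting}
Let $N\in\MM(B)$.
\begin{itemize}
\item[(a)] We have $N=N_{0}\oplus N_{1}$, where $N_{0}\in\gp{B}$ and $N_{1}$ is free over $R$.
\item[(b)] Suppose that $\sEnd(N)$ is nonzero and indecomposable as an algebra. Then $N\in\gp{B}$ if and only if $N$ is not free over $R$.
\end{itemize}
\end{lemma}

\begin{proof}
Identify the algebra $R$ with $kC_{p}$ and view $N$ as a module for $G\times C_{p}$. The cohomology variety of this group is $V_{G}\times\mathbb{A}^{1}$. As $N$ is projective over $kG$, its support variety meets the hypersurface $V_{G}\times\set{0}$ only at the origin, and so is a finite union of lines. By Carlson's connectedness theorem \cite{Carlson} we have $N=N_{0}\oplus N_{1}$, where the variety of $N_{0}$ is contained in the line $\set{0}\times\mathbb{A}^{1}$ and the variety of $N_{1}$ meets this line only at the origin. Then $N_{1}$ is free over $R$.

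The module $kG$, with $C_{p}$ acting trivially, has variety $\set{0}\times\mathbb{A}^{1}$. The thick subcategory that it generates is a tensor ideal, since the tensor product of $kG$ with a simple module is a sum of copies of $kG$. Thick tensor ideals are determined by their varieties \cite[Theorem~3.4]{BCR}, so this subcategory contains $N_{0}$. Multiplying by the block idempotent gives $N_{0}\in\gp{B}$. This proves (a).

By orthogonality $\sEnd(N)=\sEnd(N_{0})\times\sEnd(N_{1})$. Under the hypothesis of (b) one of the factors vanishes, so $N$ lies in $\gp{B}$ or is free over $R$. If both held then $N$ would be orthogonal to itself, contrary to $\sEnd(N)\neq 0$.
\end{proof}

Let $c\in Z(B)$ satisfy $c^{p}=0$. Then $(N,y)\mapsto(N,y+c)$ is an exact autoequivalence of $\MM(B)$, which we call \textit{twisting by }$c$. Set
\begin{equation*}
\XX(B)=\set{c\in Z(B):c^{p}=0\text{ and }(B,c)\text{ is not free over }R}.
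\end{equation*}
Clearly $\XX(B)$ contains $0$ and is stable under multiplication by units of $Z(B)$.

\begin{lemma}\label{lem:subspace}
Let $c\in Z(B)$ with $c^{p}=0$. Then $c\in\XX(B)$ if and only if twisting by $c$ maps $\gp{B}$ into itself. In particular, $\XX(B)$ is a $k$-subspace of $Z(B)$.
\end{lemma}

\begin{proof}
We have $\sEnd(B,c)\iso B$. So by Lemma \ref{lem:splitting}(b), $c\in\XX(B)$ if and only if $(B,c)\in\gp{B}$, and the first claim follows. Twisting by $c+c'$ is the composite of twisting by $c$ and by $c'$, so $\XX(B)$ is closed under addition.
\end{proof}

Finally, a \textit{grading} of an object $M\in\MM(B)$ is a decomposition $M=\bigoplus_{i\in\Z}M_{i}$ of $B$-modules, together with an integer $m>0$, such that $tM_{i}\subseteq M_{i+m}$ for all $i$. A graded object is an iterated extension of the objects $(M_{i},0)$, so it lies in $\gp{B}$. The algebra $\End_{B}(M)$ is then $\Z$-graded, and $\partial$ has degree $m$. This grading is defined by the projections onto the $M_{i}$. Hence central elements have degree $0$, and elements of nonzero degree are sums of commutators.

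\section{Hochschild Cochains}\label{sec:hochschild}

\subsection{A Periodic Complex}

Let $L=(L^{n},\delta)$ be a cochain complex of $R$-modules that is bounded below, and write $\partial$ for the action of $t$. Set $\partial_{n}=\partial$ if $n$ is even and $\partial_{n}=\partial^{p-1}$ if $n$ is odd. Define endomorphisms $d^{+}$ and $d^{-}$ of $\prod_{n}L^{n}$ by
\begin{equation*}
(d^{+}\phi)_{n}=\delta\phi_{n-1}-\partial_{n}\phi_{n}\qquad\text{and}\qquad(d^{-}\psi)_{n}=\delta\psi_{n-1}+\partial_{n+1}\psi_{n}.
\end{equation*}
Then $d^{+}d^{-}=d^{-}d^{+}=0$, and we set
\begin{equation*}
\HH^{+}(L)=\ker(d^{+})/\im(d^{-})\qquad\text{and}\qquad\HH^{-}(L)=\ker(d^{-})/\im(d^{+}).
\end{equation*}
Elements of $\ker(d^{+})$ are called \textit{cycles}. We say that $L$ is \textit{negligible} if $\HH^{\pm}(L)=0$.

A short exact sequence of complexes gives a long exact sequence of the groups $\HH^{\pm}$, and $R$-linearly homotopic maps induce the same maps on them. If $L$ has a decreasing filtration by subcomplexes that is finite in each degree and has negligible quotients, then $L$ is negligible: one solves for a preimage under $d^{\pm}$ one layer at a time, and the process converges in the product. In particular a complex of free $R$-modules is negligible.

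For a $k$-algebra $E$ let $C(E)$ denote the Hochschild complex, so that $C^{n}(E)=\Hom_{k}(E^{\tensor n},E)$. If $E=\End_{B}(N)$ with $N\in\MM(B)$ then $\partial$ is a derivation of $E$, and $C(E)$ is a complex of $R$-modules.

\begin{lemma}\label{lem:morita}
Let $N_{0},N_{1}\in\MM(B)$ with $N_{1}\in\gp{N_{0}}$. Set $N=N_{0}\oplus N_{1}$ and $E=\End_{B}(N)$, let $\epsilon\in E$ be the projection onto $N_{0}$, and set $E_{0}=\epsilon E\epsilon$. Then the restriction map $C(E)\to C(E_{0})$, $\phi\mapsto\epsilon\phi(\cdot)\epsilon$, induces isomorphisms on $\HH^{\pm}$.
\end{lemma}

\begin{proof}
For $X\in\MM(B)$ write $X^{\vee}=\Hom_{B}(X,N_{0})$, a left $E_{0}$-module. Let $L(X)$ be the complex
\begin{equation*}
\Hom_{B}(N,X)\to\Hom_{k}(X^{\vee},N^{\vee})\to\Hom_{k}(E_{0}\tensor X^{\vee},N^{\vee})\to\cdots
\end{equation*}
obtained by augmenting the bar complex for $\operatorname{Ext}_{E_{0}}(X^{\vee},N^{\vee})$. This is a complex of $R$-modules. It is exact as a functor of $X$, because short exact sequences in $\MM(B)$ split over $B$. Its terms are free if $X$ is projective over $B\tensor_{k}R$. If $X=N_{0}$ then the usual contracting homotopy commutes with $\partial$, since $\partial\epsilon=0$. It follows that $V\tensor_{k}L(X)$ is negligible for every $X\in\gp{N_{0}}$ and every finite-dimensional $R$-module $V$. This applies to $X=N$.

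Let $P$ be the bar resolution of $E$, with terms $P_{j}=E\tensor E^{\tensor j}\tensor E$, and let $\iota:P'\to P$ be the inclusion of the subcomplex with terms $P_{i}'=E\epsilon\tensor E_{0}^{\tensor i}\tensor\epsilon E$. Write an upper star for the effect of the functor of bimodule homomorphisms into $E$. The map in the statement is $\iota^{\ast}$. Let
\begin{equation*}
\alpha:P'\tensor_{E}P\to P\qquad\text{and}\qquad\beta:P'\tensor_{E}P\to P'
\end{equation*}
be induced by the augmentations of $P'$ and of $P$, respectively.

Filter the cone of $\alpha^{\ast}$ by the index $j$. Up to shift the quotients are the complexes $\Hom_{k}(E^{\tensor j},L(N))$, so the cone is negligible. Filter the cone of $\beta^{\ast}$ by the index $i$. The augmentation $\epsilon P\to\epsilon E$ is a homotopy equivalence of complexes of right $E$-modules, by a homotopy that commutes with $\partial$. So the quotients are $R$-linearly contractible, and this cone is negligible too. Finally, $\alpha$ and $\iota\beta$ are homotopic by the standard homotopy
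\begin{equation*}
(x_{0}|\cdots|x_{i+1})\tensor(x_{0}'|\cdots|x_{j+1}')\mapsto\pm(x_{0}|\cdots|x_{i+1}x_{0}'|\cdots|x_{j+1}'),
\end{equation*}
which again commutes with $\partial$. Since $\alpha^{\ast}$ and $\beta^{\ast}$ induce isomorphisms on $\HH^{\pm}$, so does $\iota^{\ast}$.
\end{proof}

\subsection{Weights}

Let $N\in\MM(B)$ be graded, with $t$ of degree $m$, and let $E=\End_{B}(N)$. Each $C^{n}(E)$ is a finite-dimensional graded vector space and $\delta$ has degree $0$. Define integers $0=w_{0}<w_{1}<w_{2}<\cdots$ by $w_{n}=w_{n-1}+\deg(\partial_{n})$. A cycle $\phi$ has \textit{weight }$w$ if $\phi_{n}$ is homogeneous of degree $w-w_{n}$ for every $n$. If $\phi$ is any cycle then the components of the $\phi_{n}$ in degrees $w-w_{n}$ form a cycle of weight $w$, and this cycle lies in $\im(d^{-})$ if $\phi$ does. So $\HH^{+}(C(E))$ is the product of its weight spaces.

\begin{proposition}\label{prop:weights}
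Let $M\in\MM(B)$ be graded, assume that $\gp{M}=\gp{B}$, and set $\Lambda=\End_{B}(M)$. Let $\phi$ be a cycle for $C(\Lambda)$ of weight $w<w_{n}$. Then $\phi$ is congruent modulo $\im(d^{-})$ to a cycle $\phi'$ with $\phi_{l}'=0$ for all $l\geq n$.
\end{proposition}

\begin{proof}
Place $B$ in degree $0$ and set $E=\End_{B}(M\oplus B)$. By Lemma \ref{lem:morita} the restriction maps
\begin{equation*}
\HH^{+}(C(\Lambda))\longleftarrow\HH^{+}(C(E))\longrightarrow\HH^{+}(C(B))
\end{equation*}
are isomorphisms, and they preserve weights. The complex $C(B)$ is concentrated in internal degree $0$ and $\partial$ acts on it as zero. So $\HH^{+}(C(B))=\prod_{i}HH^{i}(B)$, where $HH^{i}(B)$ has weight $w_{i}$. It therefore suffices to lift each class in $HH^{i}(B)$ to a cycle $\phi'$ for $C(E)$ with $\phi_{l}'=0$ for $l>i$.

By ordinary Morita invariance $C(E)\to C(B)$ is a quasi-isomorphism. So the given class lifts to a cocycle $\phi_{i}'\in C^{i}(E)$ of degree $0$, and every cocycle in $C(E)$ of positive degree is a coboundary. In particular $\partial_{i}\phi_{i}'=\delta\phi_{i-1}'$ for some homogeneous $\phi_{i-1}'$ of positive degree. Since $\partial_{i-1}\partial_{i}=0$, the cochain $\partial_{i-1}\phi_{i-1}'$ is again a cocycle of positive degree, and we may continue downward. At the last step $\partial_{0}\phi_{0}'$ is a $0$-cocycle of positive degree, so it vanishes. We obtain a cycle $(\phi_{0}',\ldots,\phi_{i}',0,\ldots)$. The terms of positive degree restrict to zero in $C(B)$, so this cycle lifts the given class.
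\end{proof}

\subsection{Graded Blocks}

The next lemma is where we use that a block lifts to characteristic $0$.

\begin{lemma}\label{lem:gradedblock}
Let $A$ be a block algebra of a finite group over $k$, equipped with a $\Z$-grading such that $\dim A_{j}=\dim A_{-j}$ for all $j$. If $HH^{2}(A)$ vanishes in negative degrees then $Z(A)\subseteq A_{0}$.
\end{lemma}

\begin{proof}
Let $\widetilde{A}$ be the corresponding block over $\OO$ and let $\pi$ be a uniformizer of $\OO$. Lifting a homogeneous basis of $A$ gives a grading of the $\OO$-module $\widetilde{A}$. The multiplication $\mu$ of $\widetilde{A}$ then has homogeneous components $\mu_{j}$, and $\mu_{j}\equiv 0\pmod{\pi}$ for $j\neq 0$.

We claim that the basis can be chosen so that $\mu_{j}=0$ for all $j<0$. Suppose that $\sum_{j<0}\mu_{j}=\pi^{n}\nu$ with $n\geq 1$. The negative part of the associative law, read modulo $\pi^{n+1}$, says that the reduction of $\nu$ is a Hochschild $2$-cocycle of $A$. By hypothesis it is the coboundary of a linear map $f$. Changing the basis by $1\pm\pi^{n}\tilde{f}$, where $\tilde{f}$ lifts $f$, makes the negative part of $\mu$ divisible by $\pi^{n+1}$. The claim follows because $\OO$ is complete.

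Let $x_{1},\ldots,x_{r}$ be such a basis, with degrees $d_{1},\ldots,d_{r}$. Now $\mu_{0}$ is itself an associative multiplication, and it reduces to that of $A$. Let $\tau(x,x')$ be the trace of the composite of the left multiplications by $x$ and $x'$ with respect to $\mu$, and define $\tau_{0}$ in the same way using $\mu_{0}$. Then $\tau(x_{i},x_{j})=0$ if $d_{i}+d_{j}>0$, and $\tau(x_{i},x_{j})=\tau_{0}(x_{i},x_{j})$ if $d_{i}+d_{j}=0$. Also $\tau_{0}(x_{i},x_{j})=0$ unless $d_{i}+d_{j}=0$. Since $\sum d_{i}=0$, expanding the determinants gives
\begin{equation*}
\det(\tau_{0}(x_{i},x_{j}))=\det(\tau(x_{i},x_{j})).
\end{equation*}
The right side is nonzero because $\K\tensor_{\OO}\widetilde{A}$ is semisimple.

Let $Z_{0}$ be the center of $(\widetilde{A},\mu_{0})$, a pure graded sublattice. A homogeneous element of $Z_{0}$ of nonzero degree acts nilpotently and commutes with all left multiplications. So it lies in the radical of $\tau_{0}$ and must vanish. Thus $Z_{0}$ is concentrated in degree $0$. On the other hand, the lowest homogeneous component of any element of $Z(\widetilde{A})$ lies in $Z_{0}$. Hence the rank of $Z_{0}$ is at least the rank of $Z(\widetilde{A})$, which is $\dim_{k}Z(A)$. It follows that $Z_{0}$ maps onto $Z(A)$.
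\end{proof}

\section{Central Elements of a Fusion System}\label{sec:central}

Let $B=kGb$ be a block algebra. We use the same symbol for a block idempotent over $k$ and for its lift to $\OO$, and we write $\br_{P}$ for the Brauer homomorphism. Fix a maximal $B$-Brauer pair $(D,e_{D})$, write $(P,e_{P})$ for its subpairs, and let $\FF$ be the associated fusion system (see \cite[Part~IV]{AKO}). Every $B$-Brauer element is conjugate to one of the form $(u,e_{\gp{u}})$ with $u\in D$. The center $Z(\FF)$ is the subgroup of $Z(D)$ consisting of those $u\in D$ that are $\FF$-conjugate to no other element of $D$.

Throughout this section $u$ denotes an element of $D$ with $u^{p}\in Z(G)$. Set
\begin{equation*}
e=e_{\gp{u}},\qquad A=kC_{G}(u)e,\qquad M=eB,\qquad\Lambda=eBe=\End_{B}(M).
\end{equation*}
Then $M$ is an $(A,B)$-bimodule, projective on both sides. The linear projection $kG\to kC_{G}(u)$ restricts to a homomorphism of $(A,A)$-bimodules $\pr:\Lambda\to A$, and $\pr(ab)=a$ for $a\in A$. We identify $A$ with the unital subalgebra $Ab$ of $\Lambda$, so that
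\begin{equation*}
\Lambda=A\oplus I,\qquad I=\ker(\pr).
\end{equation*}

\begin{definition}
An element $y\in\Lambda$ is \textit{admissible} if $y^{p}=0$, if $y$ commutes with $A$, and if $\partial=\ad(y)$ stabilizes $I$ and makes it a free $R$-module.
\end{definition}

If $y$ is admissible then $\im(\partial^{p-1})=\ker(\partial)\cap I$. So $\pr$ is multiplicative on $\ker(\partial)$ and induces an algebra isomorphism
\begin{equation}\label{eqn:end}
\sEnd(M,y)=\widehat{H}(\Lambda)\isoto A.
\end{equation}

\begin{lemma}\label{lem:admissible}
If $z\in Z(B)$ satisfies $z^{p}=u^{p}b$ then $y=(ub-z)e$ is admissible.
\end{lemma}

\begin{proof}
Only the last condition needs proof. Conjugation by $u$ is an operator $\gamma$ with $\gamma^{p}=1$, and $kG$ is the direct sum of the trivial module $kC_{G}(u)$ and a free $kC_{p}$-module. The direct summand $\Lambda$ of $kG$ has Brauer quotient $e\br_{\gp{u}}(b)kC_{G}(u)e=A$. So $I$ has Brauer quotient zero, and is free with respect to $\gamma-1$. Now $\ad(y)=\ad(u)$ is the product of $\gamma-1$ and right multiplication by $u$, and the latter is invertible and commutes with $\gamma$.
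\end{proof}

We abbreviate the object $(M,(ub-z)e)$ to $(eB,u-z)$.

\begin{lemma}\label{lem:generates}
Let $y$ be admissible and assume that $(M,y)$ is not free over $R$. Then the functor
\begin{equation*}
F:\MM(A)\to\MM(B),\qquad(X,x)\mapsto(X\tensor_{A}M,\,x\tensor 1+1\tensor y)
\end{equation*}
induces an equivalence $\gp{A}\isoto\gp{B}$. In particular $\gp{(M,y)}=\gp{B}$. Moreover, $Z(\Lambda)=Z(B)e$.
\end{lemma}

\begin{proof}
The functor $F$ has the right adjoint $F^{\ast}=\Hom_{B}(M,\cdot)$. Both are exact and preserve projectives, so they induce adjoint functors between the stable categories. As $F^{\ast}F(A)=A\oplus I$ and $I$ is free over $R$, the functor $F$ is bijective on stable homomorphisms from $A$ to its shifts. So it induces an equivalence from $\gp{A}$ onto $\gp{M}$, where $M$ stands for $(M,y)$. By (\ref{eqn:end}) and Lemma \ref{lem:splitting}(b) we have $M\in\gp{B}$.

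Let $P$ be an indecomposable projective $B$-module. By Lemma \ref{lem:splitting}(a), applied to $A$, we have $F^{\ast}(P)=X_{0}\oplus X_{1}$ with $X_{0}\in\gp{A}$ and $X_{1}$ orthogonal to $\gp{A}$. The counit $F(X_{0})\to P$ is then bijective on stable homomorphisms from objects of $\gp{M}$, so its cone $P'$ is orthogonal to $\gp{M}$. Since orthogonality is symmetric, the triangle splits and $P$ is stably isomorphic to $F(X_{0})\oplus P'$. But $\sEnd(P)=\End_{B}(P)$ is local. So either $P\in\gp{M}$ or $P$ is orthogonal to $\gp{M}$.

For projective $B$-modules we have $\sHom(P,Q)=\Hom_{B}(P,Q)$. As $B$ is a block, the same alternative must hold for all $P$. It cannot be the second, because $M$ is not free over $R$. Thus $\gp{M}=\gp{B}$.

Finally, let $S$ be a simple $B$-module, with $t$ acting as zero. If $\Hom_{B}(M,S)$ were zero then $\Hom_{B}(N,S)$ would be free over $R$ for all $N\in\gp{M}$, which is false for $N=B$. So $M$ is a progenerator, and $Z(\Lambda)=Z(B)e$.
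\end{proof}

\begin{lemma}\label{lem:correct}
Let $y$ be admissible and assume that $(M,y)$ is not free over $R$. Then $y-\pr(y)$ has the same two properties.
\end{lemma}

\begin{proof}
Set $\xi=\pr(y)$. The main point is to prove that $\xi\in\XX(A)$.

Let $s$ be an indeterminate. We first show that $(1+s)y$ is conjugate in $\Lambda[[s]]$ to $y+a$ for some $a\in A[[s]]$ with $a\equiv s\xi\pmod{s^{2}}$. Suppose that some conjugate is congruent to $y+a+s^{n}x$ modulo $s^{n+1}$, where $a\in sA[s]$ and $x\in I$. For $n=1$ this holds with $a=s\xi$. Taking $p$-th powers and using (\ref{eqn:norm}) gives
\begin{equation*}
a^{p}+s^{n}\partial^{p-1}x\equiv 0\pmod{s^{n+1}}.
\end{equation*}
The two terms lie in $A[s]$ and $I[s]$, respectively, so $\partial^{p-1}x=0$. As $I$ is free, $x=\partial h$ for some $h$, and conjugation by $1+s^{n}h$ removes the term $s^{n}x$. We add the $A$-component of the next error term to $a$ and continue. In the limit we obtain the required $a$, and $a^{p}=0$.

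Extend scalars to the field $k'=k((s))$, and indicate this by a prime. Rescaling $t$ is an autoequivalence that fixes $B'$. So the object
\begin{equation*}
N=(M',y+a)\iso(M',(1+s)y)
\end{equation*}
lies in $\gp{B'}=\gp{(M',y)}$, and $\sEnd(N)$ has dimension $\dim_{k}A$.

The operator $\ad(y+a)$ stabilizes $A'$ and $I'$. It makes $I'$ a free module, since the rank of its $(p-1)$-st power is at least the rank at $s=0$. Therefore $\widehat{H}(A',\ad(a))$ has dimension $\dim_{k}A$, which means that $a$ is central in $A'$. In the same way, the module of $B'$-homomorphisms from $(M',y)$ to $N$ is the direct sum of $(A',a)$ and a free module. As $N$ is a nonzero object of $\gp{(M',y)}$, it is not orthogonal to $(M',y)$. Hence $(A',a)$ is not free.

Now $\XX(A)$ is defined inside $Z(A)$ by polynomial equations over $k$, namely $c^{p}=0$ and the condition that $c^{p-1}$ have rank less than $(\dim A)/p$. We have shown that $a$ satisfies these equations. By Lemma \ref{lem:subspace} their solution set over $k$ is a linear subspace, so by the Nullstellensatz every $k$-linear form that vanishes on $\XX(A)$ vanishes on $a$. Thus all coefficients of $a$ lie in $\XX(A)$, and in particular $\xi\in\XX(A)$.

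It follows that $\xi^{p}=0$ and that $(A,-\xi)\in\gp{A}$. By Lemma \ref{lem:generates} the object $F(A,-\xi)=(M,y-\xi)$ lies in $\gp{B}$ and has stable endomorphism algebra isomorphic to $A$. So it is not free over $R$. The operator $\ad(y-\xi)$ kills $A$ and stabilizes $I$, and comparing dimensions shows that $\widehat{H}(I)=0$ with respect to it. So $y-\xi$ is admissible.
\end{proof}

\begin{lemma}\label{lem:grading}
If $y$ is admissible and $y\in I$ then $(M,y)$ admits a grading.
\end{lemma}

\begin{proof}
We may assume that $y\neq 0$. Since $\partial y=0$ and $I$ is free, there is an element $\theta\in I$ with $[\theta,y]=y$. For $c\in k$ let $\Lambda^{(c)}$ be the generalized $c$-eigenspace of $\ad(\theta)$. This is a grading of $\Lambda$ by the additive group of $k$, with $y\in\Lambda^{(1)}$. For $a\in A$ the element $[\theta,a]$ lies in $\ker(\partial)\cap I$. So $\ad(\theta)$ acts as zero on $\ker(\partial^{p-1})/\im(\partial)$, which is spanned by the image of $A$. It follows that
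\begin{equation}\label{eqn:tangent}
\ker(\partial^{p-1})\cap\Lambda^{(1)}=\partial\Lambda^{(0)}.
\end{equation}

The algebraic group $\mathbf{G}$ of units of $\Lambda^{(0)}$ acts by conjugation on the variety $\mathbf{V}=\set{x\in\Lambda^{(1)}:x^{p}=0}$. By (\ref{eqn:norm}) the left side of (\ref{eqn:tangent}) contains the tangent space of $\mathbf{V}$ at $y$. The right side is the image of the differential of the orbit map. Hence the orbit of $y$ is open in $\mathbf{V}$, and so it contains all but finitely many points of the line $ky$.

The stabilizer of this line in $\mathbf{G}$ therefore acts on it through a character with infinite image. Such a character is nontrivial on a maximal torus. So there are a cocharacter $\rho:k^{\times}\to\mathbf{G}$ and an integer $m>0$ such that $\rho(\lambda)y\rho(\lambda)^{-1}=\lambda^{m}y$ for all $\lambda$. The weight spaces of $\rho$ on $M$ form a grading.
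\end{proof}

We can now prove the result on which Theorem \ref{thm:introA} rests.

\begin{theorem}\label{thm:isolated}
Let $u\in D$ and $z\in Z(B)$ be such that $u^{p}\in Z(G)$ and $z^{p}=u^{p}b$, and set $e=e_{\gp{u}}$. If $(eB,u-z)$ is not free over $R$ then $u\in Z(\FF)$.
\end{theorem}

\begin{proof}
By Lemmas \ref{lem:admissible}--\ref{lem:grading} there is an admissible $y$ such that $(M,y)$ is graded and generates $\gp{B}$, and we have $Z(\Lambda)=Z(B)e$. The grading of $\Lambda$ passes to $\widehat{H}(\Lambda)$, and we transport it to $A$ by (\ref{eqn:end}). Note that $A$ need not be a graded subalgebra of $\Lambda$.

Let $\sigma:kG\to k$ be the standard symmetrizing form. It vanishes on commutators, hence on all elements of $\Lambda$ of nonzero degree, and $\sigma\circ\pr=\sigma$ on $\Lambda$. So $\sigma$ vanishes on $A_{j}$ for $j\neq 0$. As it is a symmetrizing form for $A$, we get $\dim A_{j}=\dim A_{-j}$ for all $j$.

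Define $r:C(\Lambda)\to C(A)$ by restricting a cochain to $A$ and then applying $\pr$. This is a map of complexes and $r\partial=0$. Decomposing $C^{n}(\Lambda)$ according to $\Lambda=A\oplus I$ shows that the terms of $\ker(r)$ are free over $R$ and that $r$ maps $\ker(\partial)$ onto $C(A)$. On $\ker(\partial)$ the map $r$ preserves degrees, since there it sends a cochain to the multilinear map that it induces on $\widehat{H}(\Lambda)$.

Let $n$ be even and let $\eta\in C^{n}(A)$ be a cocycle of degree $j$. We construct a cycle $\phi$ of weight $w_{n}+j$ with $r\phi_{n}=\eta$. Set $\phi_{l}=0$ for $l<n$, and choose $\phi_{n}\in\ker(\partial)$ of degree $j$ with $r\phi_{n}=\eta$. Then $\delta\phi_{n}$ lies in $\ker(r)$ and is killed by $\partial_{n}$. So $\delta\phi_{n}=\partial_{n+1}\phi_{n+1}$ for some $\phi_{n+1}\in\ker(r)$. Now $\delta\phi_{n+1}$ lies in $\ker(r)$ and is killed by $\partial_{n+1}$, and so on. This produces a cycle, and we take its component of weight $w_{n}+j$.

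Apply this with $n=2$ and $j<0$. By Proposition \ref{prop:weights} we have $\phi=\phi'+d^{-}\psi$ with $\phi_{2}'=0$, and so $\eta=\delta(r\psi_{1})$. Thus $HH^{2}(A)$ vanishes in negative degrees, and Lemma \ref{lem:gradedblock} gives $Z(A)\subseteq A_{0}$.

We may therefore apply the construction again with $n=0$, $j=0$ and $\eta=ue$. The weight is $0<w_{1}$, so $\phi=\phi'+d^{-}\psi$ with $\phi_{1}'=0$. Then $\delta\phi_{0}'=0$, that is, $\phi_{0}'\in Z(\Lambda)$, and $\pr(\phi_{0}')=ue$. Hence there is an element $c\in Z(B)$ such that
\begin{equation}\label{eqn:brauer}
\br_{\gp{u}}(c)e_{\gp{u}}=ue_{\gp{u}}.
\end{equation}

Set $P=C_{D}(u)$. Applying $\br_{P}$ to (\ref{eqn:brauer}) and multiplying by $e_{P}$ gives $\br_{P}(c)e_{P}=ue_{P}$. The left side is fixed by $N_{D}(P)$, and $v\mapsto ve_{P}$ is injective on $Z(P)$. So $N_{D}(P)$ centralizes $u$, which forces $P=D$. We conclude that $\br_{D}(c)e_{D}=ue_{D}$. If $u'\in D$ is $\FF$-conjugate to $u$ then (\ref{eqn:brauer}) also holds for $u'$, because $c$ is central. So $u'\in Z(D)$ and $u'e_{D}=\br_{D}(c)e_{D}=ue_{D}$. Hence $u'=u$.
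\end{proof}

\section{Central Units of Finite Order}\label{sec:units}

We keep the notation $B=kGb$, $(D,e_{D})$ and $\FF$, and we write $\overline{z}$ for the image in $B$ of an element $z\in\OO Gb$. A \textit{scalar} is an element of $\OO b$. Whether a unit is a scalar, or is trivial, is unaffected by a finite extension of $\OO$, so we adjoin roots of unity whenever it is convenient.

\subsection{Trivial Units}

\begin{lemma}\label{lem:characters}
Let $z\in Z(\OO Gb)$ satisfy $z^{p}=gb$ for some $p$-element $g\in Z(G)$. If $z$ is not a scalar then there is an element $u\in D$ such that $u\neq 1$, $u^{p}=g$, and $(e_{\gp{u}}B,u-\overline{z})$ is not free over $R$.
\end{lemma}

\begin{proof}
For $\chi\in\Irr(b)$ let $\omega_{\chi}$ be the root of unity by which $z$ acts. For a $B$-Brauer element $(u,e)$ let $V_{(u,e)}\subseteq\C^{\Irr(b)}$ be the span of the corresponding columns of the generalized decomposition matrix. These columns are the vectors $(\chi(uj))_{\chi}$, where $j$ is a primitive idempotent of $\OO C_{G}(u)e$. As $(u,e)$ runs through representatives of the conjugacy classes, the spaces $V_{(u,e)}$ form an orthogonal decomposition of $\C^{\Irr(b)}$ (see \cite[Chapter~5]{Navarro}). The orthogonal projection onto $V_{(1,b)}$ has entries
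\begin{equation*}
m_{\chi\psi}=\frac{1}{|G|}\sum_{x\in G_{p'}}\chi(x)\psi(x^{-1}),
\end{equation*}
and the relation $m_{\chi\psi}\neq 0$ connects $\Irr(b)$ \cite[Theorem~3.19]{Navarro}.

The $\omega_{\chi}$ are not all equal, so the unitary matrix $\operatorname{diag}(\omega_{\chi})$ does not commute with this projection. Therefore it does not stabilize $V_{(1,b)}$. So there are an element $1\neq u\in D$ and idempotents $i\in\OO Gb$ and $j\in\OO C_{G}(u)e_{\gp{u}}$ such that
\begin{equation*}
\sum_{\chi\in\Irr(b)}\omega_{\chi}^{-1}\chi(uj)\chi(i)\neq 0.
\end{equation*}
This number is the trace of left multiplication by $x=uz^{-1}$ on the lattice $L=j\OO Gi$.

The operator $x^{p}$ is left multiplication by the $p$-element $u^{p}g^{-1}$, and $L$ is free over $\OO\gp{u^{p}g^{-1}}$. A lattice for a cyclic $p$-group is free as soon as it is free over some nontrivial subgroup, and a generator then has trace $0$. Hence $u^{p}=g$. Now $L$ is an $\OO C_{p}$-lattice via $x$, and it is not free. So its reduction is not free over $kC_{p}$. This reduction is a direct summand of $e_{\gp{u}}B$, and $u-z$ acts as $(x-1)z$. The result follows.
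\end{proof}

\begin{lemma}\label{lem:scalar}
Let $z\in Z(\OO Gb)$ satisfy $z^{p}=b$. If $\overline{z}-b\in\XX(B)$ then $z$ is a scalar.
\end{lemma}

\begin{proof}
Suppose not, and let $u$ be the element of order $p$ given by Lemma \ref{lem:characters}. By Lemma \ref{lem:admissible}, (\ref{eqn:end}) and Lemma \ref{lem:splitting}(b), $(e_{\gp{u}}B,u-\overline{z})$ is a nonzero object of $\gp{B}$. By Lemma \ref{lem:subspace} so is its twist by $\overline{z}-b$. But this twist is $(e_{\gp{u}}B,u-1)$, which is free over $R$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:trivial}
If $Z(\FF)\leq Z(G)$ then every central unit of finite order in $\OO Gb$ is trivial.
\end{theorem}

\begin{proof}
Suppose that $z$ is a nontrivial central unit of finite order. Since $Z(\OO Gb)$ is local, the $p'$-part of $z$ is a scalar. After replacing $z$ by a power, and then by a scalar multiple, we may assume that $z^{p}=gb$ for some $p$-element $g\in Z(G)$. Let $u$ be as in Lemma \ref{lem:characters}. By Theorem \ref{thm:isolated} we have $u\in Z(\FF)\leq Z(G)$. Then $e_{\gp{u}}=b$ and $ub-\overline{z}\in\XX(B)$, so $u^{-1}\overline{z}-b\in\XX(B)$. As $(u^{-1}z)^{p}=b$, Lemma \ref{lem:scalar} shows that $u^{-1}z$ is a scalar. So $z$ is trivial, a contradiction.
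\end{proof}

The $Z_{p}^{\ast}$-theorem states that if $O_{p'}(G)=1$ and $S$ is a Sylow $p$-subgroup of $G$ then $Z(\FF_{S}(G))=Z(G)$. It is due to Glauberman \cite{Glauberman} for $p=2$ and follows from the classification of finite simple groups for odd $p$; see \cite[Theorem~A]{HS} for this formulation.

\begin{corollary}\label{cor:principal}
Let $b$ be the principal block of a finite group $G$. The central units of finite order in $\OO Gb$ are the elements $\zeta gb$, where $\zeta\in\OO$ is a root of unity and $g$ is a $p$-element whose image in $G/O_{p'}(G)$ is central.
\end{corollary}

\begin{proof}
The projection $G\to G/O_{p'}(G)$ induces an isomorphism of principal block algebras, so we may assume that $O_{p'}(G)=1$. Then $Z(G)$ is a $p$-group. The fusion system of the principal block is $\FF_{S}(G)$, so Theorem \ref{thm:trivial} applies.
\end{proof}

Since $\Z_{p}\subseteq\OO$, the same description holds for the principal block of $\Z_{p}G$.

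\subsection{Perfect Isometries}

In this subsection $\K$ is large enough for the groups considered. Let $b$ and $b'$ be blocks of $\OO G$ and $\OO H$. If $J:\Z\Irr(b')\to\Z\Irr(b)$ is a perfect isometry, its character is
\begin{equation*}
\mu(g,h)=\sum_{\psi\in\Irr(b')}J(\psi)(g)\psi(h^{-1}).
\end{equation*}

\begin{corollary}\label{cor:isometry}
Assume that the centers of the fusion systems of $b$ and $b'$ are contained in $Z(G)$ and $Z(H)$, respectively, and let $\mu$ be the character of a perfect isometry between $b$ and $b'$. Then there are an isomorphism $\varphi:O_{p}(Z(H))\isoto O_{p}(Z(G))$ and a linear character $\lambda$ of $O_{p}(Z(H))$ such that
\begin{equation*}
\mu(\varphi(v)g,vh)=\lambda(v)\mu(g,h)
\end{equation*}
for all $v\in O_{p}(Z(H))$, $g\in G$ and $h\in H$. If $\mu$ is $p$-rational, in particular if it lies in the image of the trivial source ring of $G\times H$, then $\lambda^{2}=1$.
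\end{corollary}

\begin{proof}
By \cite[Th\'eor\`eme~1.5]{Broue}, matching the central idempotents of $\psi$ and $\pm J(\psi)$ gives an algebra isomorphism $Z(\OO Hb')\isoto Z(\OO Gb)$. By Theorem \ref{thm:trivial} the group of units of finite order in $Z(\OO Gb)$ is the direct product of the roots of unity of $\OO$ and a copy of $O_{p}(Z(G))$, and likewise for $H$. So the isomorphism sends $vb'$ to $\lambda(v)^{-1}\varphi(v)b$ for an isomorphism $\varphi$ and a linear character $\lambda$. The formula follows. If $\mu$ is $p$-rational then $\lambda(v)$ is a $p$-power root of unity in the field generated by the $p'$-roots of unity, so $\lambda(v)=\pm 1$.
\end{proof}

For the next corollary we recall Weiss's theorem \cite{Weiss}, which holds over $\OO$ by \cite{MSZ}: if $N$ is a normal subgroup of a finite $p$-group $P$, and $L$ is an $\OO P$-lattice that is free over $\OO N$ and whose fixed points $L^{N}$ form a permutation module, then $L$ is a permutation module.

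\begin{corollary}\label{cor:morita}
Assume that $O_{p'}(G)=O_{p'}(H)=1$. Let $L$ be a bimodule that induces a Morita equivalence between the principal blocks of $\OO G$ and $\OO H$ and matches the trivial characters. Then $\overline{L}=\OO\tensor_{\OO Z(G)}L$ induces a Morita equivalence between the principal blocks of $G/Z(G)$ and $H/Z(H)$. Moreover, $L$ is a trivial source module if and only if $\overline{L}$ is.
\end{corollary}

\begin{proof}
Corollary \ref{cor:isometry} applies, and $\lambda=1$ because the trivial characters correspond. So $\varphi(v)x=xv$ for all $v\in Z(H)$ and $x\in L$. The equivalence therefore matches the ideals generated by the augmentation ideals of $\OO Z(G)$ and $\OO Z(H)$, which gives the first claim. The lattice $L$ is free over $\OO Z(G)$, so $L^{Z(G)\times 1}\iso\overline{L}$. Now apply Weiss's theorem to a Sylow $p$-subgroup of $G\times H$. The reverse implication is clear.
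\end{proof}

\subsection{The Converse}

We now use the main theorem of \cite{OpenAI}: the number of irreducible Brauer characters of any block equals the number of conjugacy classes of its weights. The surjectivity in the next lemma is known (see \cite{KOW}), but we include the short argument.

\begin{lemma}\label{lem:centers}
Let $u\in Z(\FF)$, $C=C_{G}(u)$ and $e=e_{\gp{u}}$. Then $c\mapsto\br_{\gp{u}}(c)e$ is an isomorphism $Z(B)\isoto Z(kCe)$.
\end{lemma}

\begin{proof}
Choose a primitive idempotent $f$ of $B^{C}$ with $\br_{\gp{u}}(f)=e$. For $a\in Z(kCe)$ we have
\begin{equation*}
\br_{\gp{u}}(\tr_{C}^{G}(af))e=\sum_{gC}\br_{\gp{u}}({}^{g}a)\br_{\gp{u}}({}^{g}f)e,
\end{equation*}
where the sum is over the cosets fixed by $u$. Suppose that the term for $gC$ is nonzero, and set $v=u^{g}\in C$. Then $\br_{\gp{v}}(f)e^{g}\neq 0$. So the pointed group of $C$ defined by $f$ contains a local pointed group associated with $(\gp{v},e^{g})$. It also contains one associated with $(D,e_{D})$, and this one is maximal local. Maximal local pointed subgroups are $C$-conjugate, and inclusion of local pointed groups implies inclusion of Brauer pairs \cite[Sections~18 and~40]{Thevenaz}. So some $C$-conjugate of $(\gp{v},e^{g})$ is a subpair of $(D,e_{D})$. As $u\in Z(\FF)$, this forces $v=u$, that is, $g\in C$. The sum is therefore $a$, and the map is surjective.

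It remains to see that $b$ and $e$ have the same number of irreducible characters. The block $e$ has $(D,e_{D})$ as a maximal pair and has fusion system $\FF$. Weights of $b$ arise from the groups $N_{G}(Q,e_{Q})$ with $Q$ an $\FF$-centric subgroup. Any such $Q$ contains $u$, and $N_{G}(Q,e_{Q})\leq C$. So $b$ and $e$ have equally many weights, hence equally many irreducible Brauer characters. The same argument applies to the blocks $e_{\gp{x}}$ and $e_{\gp{x,u}}$ for each fully $\FF$-centralized $x\in D$. Summing over the $\FF$-classes of elements $x$ gives the result, by Brauer's formula.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $u\in Z(\FF)$ with $u^{p}\in Z(G)$, and set $e=e_{\gp{u}}$. Then there is an element $z_{u}\in Z(\OO Gb)$ such that $z_{u}^{p}=u^{p}b$ and $\br_{\gp{u}}(z_{u})e=ue$. Moreover, $(eB,u-\overline{z}_{u})\in\gp{B}$.
\end{lemma}

\begin{proof}
We may replace $\OO$ by the ring of Witt vectors of $k$. By Lemma \ref{lem:centers} there is an element $z\in Z(\OO Gb)$ with $\br_{\gp{u}}(z)e=ue$, and then $z^{p}=u^{p}b+p\nu$ for some $\nu\in Z(\OO Gb)$. Set $\tilde{y}=(ub-z)e$. In the notation of Section \ref{sec:central} its reduction $y$ is admissible and lies in $I$. By Lemma \ref{lem:grading} the object $(M,y)$ is graded, with $y$ of some degree $m>0$. In particular it lies in $\gp{B}$.

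There is a polynomial $q$ with integer coefficients such that
\begin{equation*}
\tilde{y}^{p}/p=-\nu e+\tilde{y}\,q(u,z).
\end{equation*}
Since $\pr(y)=0$, the reduction of $\tilde{y}^{p}/p$ has the same class in $\widehat{H}(\Lambda)$ as the central element $-\overline{\nu}e$. So this class has degree $0$. By (\ref{eqn:norm}) the class does not change if $\tilde{y}$ is replaced by another lift of $y$ to $e\OO Gbe$. Lift the idempotents that define the grading and choose a homogeneous lift of $y$. We see that the class also has degree $pm$. Hence it vanishes, that is, $\br_{\gp{u}}(\nu)e=0$.

By Lemma \ref{lem:centers} we now have $z^{p}\equiv u^{p}b\pmod{p^{2}}$. Every element of $b+p^{2}Z(\OO Gb)$ is the $p$-th power of an element of $b+pZ(\OO Gb)$. For odd $p$ this follows from the binomial series. For $p=2$ it amounts to solving an equation $x^{2}+x=c$, which is possible by Hensel's lemma because $k$ is algebraically closed. So $z$ can be adjusted, without changing $\overline{z}$, to satisfy $z^{p}=u^{p}b$.
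\end{proof}

\begin{theorem}\label{thm:converse}
Let $b$ be any block of $\OO G$, with fusion system $\FF$.
\begin{itemize}
\item[(a)] Every central unit of finite order in $\OO Gb$ is trivial if and only if $Z(\FF)\leq Z(G)$.
\item[(b)] The group $\set{z\in Z(\OO Gb):z^{p}=b}$, taken modulo scalars, is isomorphic to $\Omega_{1}(Z(\FF))$. In particular, the centers of the fusion systems of perfectly isometric blocks have the same rank.
\end{itemize}
\end{theorem}

\begin{proof}
One implication in (a) is Theorem \ref{thm:trivial}. If $Z(\FF)\not\leq Z(G)$, choose $u\in Z(\FF)$ with $u\notin Z(G)$ and $u^{p}\in Z(G)$. The unit $z_{u}$ of Lemma \ref{lem:lift} has $p$-power order. If it were trivial then $\overline{z}_{u}=gb$ for some $p$-element $g\in Z(G)$. Then $ue_{\gp{u}}=ge_{\gp{u}}$, so $u=g$, a contradiction.

For (b) set $\Omega=\Omega_{1}(Z(\FF))$, and choose $z_{u}$ as in Lemma \ref{lem:lift} for each $u\in\Omega$. Repeated use of Lemma \ref{lem:centers} shows that $c\mapsto\br_{\Omega}(c)e_{\Omega}$ is injective on $Z(B)$, and this map sends $\overline{z}_{u}$ to $ue_{\Omega}$. So $u\mapsto\overline{z}_{u}$ is an injective homomorphism. By Lemma \ref{lem:scalar} each $z_{u}z_{v}z_{uv}^{-1}$ is a scalar. Thus $u\mapsto z_{u}$ embeds $\Omega$ in the group under consideration.

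Now let $z\in Z(\OO Gb)$ satisfy $z^{p}=b$, and suppose that $z$ is not a scalar. Let $u$ be as in Lemma \ref{lem:characters} and set $e=e_{\gp{u}}$. Then $u\in\Omega$ by Theorem \ref{thm:isolated}, and $(eB,u-\overline{z})$ generates $\gp{B}$ by Lemma \ref{lem:generates}. Its twist by $\overline{z}-\overline{z}_{u}$ lies in $\gp{B}$ by Lemma \ref{lem:lift}. So $\overline{z}-\overline{z}_{u}\in\XX(B)$ by Lemma \ref{lem:subspace}, and hence $\overline{z}\,\overline{z}_{u}^{-1}-b\in\XX(B)$. By Lemma \ref{lem:scalar}, $zz_{u}^{-1}$ is a scalar. This proves the isomorphism. The last claim holds because a perfect isometry induces an isomorphism between the centers of the block algebras.
\end{proof}

\end{document}
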